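\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,xcolor}
\usepackage[framemethod=tikz]{mdframed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\res}{\mathsf{res}}
\newcommand{\Sparsify}{\mathsf{Sparsify}}
\newcommand{\RecMIS}{\mathsf{RecursiveMIS}}

\title{Deterministic MIS in the Congested Clique Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give deterministic algorithms for the maximal independent set (MIS) problem in the
\emph{Congested Clique} model. Here the $n$ vertices of the input graph are processors, and
any two of them may exchange $O(\log n)$ bits in a round.

The main result is a deterministic MIS algorithm that takes $O((\log\log\Delta)^3)$ rounds on
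graphs of maximum degree $\Delta$. The best earlier deterministic bound that we know of is
$O(\log\Delta)$ [Czumaj-Davies-Parter, SPAA'20]. When $\Delta\le n^{1-\epsilon}$ for a constant
$\epsilon>0$, the algorithm takes $O(\log\log\Delta)$ rounds, which matches the randomized bound
of [Ghaffari et al., PODC'18]. The algorithm adapts the recursive degree reduction with a
left-over subgraph that [Parter, ICALP'18] developed for $(\Delta+1)$ coloring. It makes use of
the unbounded local computation that the model allows.
\end{abstract}

\section{Introduction}
Maximal independent set (MIS) and $(\Delta+1)$ coloring are the two standard symmetry breaking
problems on the vertices of a graph. We study MIS in the congested clique model \cite{LPPP05}.
Each of the $n$ nodes starts with the list of its neighbors in the input graph $G$. In a round,
it may send a separate $O(\log n)$-bit message to every other node. Local computation is free.

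\paragraph{Randomized MIS in the Congested Clique Model.}
Luby's algorithm \cite{Lub86} takes $O(\log n)$ rounds. Ghaffari \cite{Gha17} used all-to-all
communication to reach $\widetilde O(\sqrt{\log\Delta})$ rounds. Ghaffari, Gouleakis, Konrad,
Mitrovi\'c and Rubinfeld \cite{GGKMR18} (see also \cite{Kon18}) then obtained
$O(\log\log\Delta)$ rounds. Their algorithm collects a random sample of the vertices at a leader,
which runs the greedy algorithm on it. The undominated vertices then have much smaller degrees, a
property that was used earlier in \cite{ACGMW15}.

\paragraph{Derandomization in the Congested Clique Model.}
For several central problems, deterministic algorithms have caught up with randomized ones.
Parter's degree reduction for $(\Delta+1)$ coloring \cite{Par18} was followed by constant-round
algorithms, first randomized \cite{CFGUZ19} and then deterministic \cite{CDP20b}. Minimum spanning
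trees \cite{Now21} and $2$-ruling sets \cite{GP24} also have deterministic constant-round
algorithms.

MIS has been an exception. Censor-Hillel, Parter and Schwartzman \cite{CPS17} gave a deterministic
$O(\log\Delta\log n)$-round algorithm, and Czumaj, Davies and Parter \cite{CDP20a} improved this
to $O(\log\Delta)$. Both derandomize a local algorithm one step at a time. Faster algorithms are
known for graphs of small arboricity \cite{FGG23}, and for $\Delta=2^{\log^{o(1)}n}$ by means of
non-explicit pseudorandom generators \cite{CDP21}. The latter paper also derandomizes massively
parallel algorithms in general, by trying a polynomial number of non-explicit seeds on separate
machines. The congested clique does not have the bandwidth for that. To the best of our knowledge,
it has remained open whether MIS can be solved deterministically in $o(\log\Delta)$ rounds on
general graphs.

\subsection{Main Results and Our Approach}
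We answer this question with an exponential improvement.
\begin{mdframed}[hidealllines=true,backgroundcolor=gray!25]
\begin{theorem}\label{thm:main}
An MIS can be computed deterministically in $O((\log\log\Delta)^3)$ rounds of the congested
clique model.
\end{theorem}
\end{mdframed}
Unless the degree is almost linear in $n$, we match the randomized bound of \cite{GGKMR18}.
\begin{mdframed}[hidealllines=true,backgroundcolor=gray!25]
\begin{theorem}\label{thm:eps}
For every constant $\epsilon>0$, an MIS of a graph with $\Delta\le n^{1-\epsilon}$ can be
computed deterministically in $O(\log\log\Delta)$ rounds of the congested clique model.
\end{theorem}
\end{mdframed}
The algorithms are uniform, but the nodes perform exhaustive searches that take exponential time.
We do not know how to get these bounds with polynomial-time local computation. We also do not
reach $O(\log\log\Delta)$ rounds when $\Delta=n^{1-o(1)}$.

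\paragraph{The Challenges and the Pool Refinement Technique.}
Our starting point is the scheme of \cite{Par18}. That algorithm recursively splits the vertices
into parts of smaller degree, and it absorbs the fluctuations of the split in a small
\emph{left-over} subgraph that is solved last. Its deterministic variant fixes random bits in
large chunks, with one leader for each possible value of a chunk. In coloring, the parts become
independent once they receive disjoint palettes. There is no such device for MIS. We therefore
use the recursive splitting for another purpose, namely to \emph{search} for one good sample.

The analysis of the greedy algorithm exposes the sample one vertex at a time, and it is not known
to work with bounded independence. By Newman's argument \cite{New91}, there is still a fixed list
of samples, most of which are good for any given graph. The union bound calls for about
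$\Delta^2$ samples. Testing one sample exactly takes a message on every edge, so only about
$n/\Delta$ samples can be tested in a round. This is enough for small degrees. For larger degrees,
one would like to test a sample on a few \emph{witness} edges. But the list is fixed, so the input
may contain bad samples that pass their tests. Only the \emph{average} of many tests can be trusted.

We therefore work with averages throughout. A \emph{pool} is a sequence of disjoint vertex blocks,
and a sample takes one vertex from each block. Initially, the blocks partition the graph. In each
stage, we split every block into $k$ parts and keep one part of each, so that the average quality
of a sample stays good. There are $k^r$ ways to do this for $r$ blocks, but we show that a fixed
list of roughly $k^2$ of them suffices. A smaller pool touches fewer edges, so it is cheaper to
evaluate, and the next stage can afford a larger $k$. The blocks shrink at a doubly exponential
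rate until each is a single vertex.

The sample found in this way removes most of the edges, but it may leave a few vertices of high
degree. Our concentration bounds need a small maximum degree. As in \cite{Par18}, we move the
exceptional vertices to a left-over subgraph and solve that subgraph last.

\paragraph{Paper Organization.}
Section~\ref{sec:small} collects the tools and handles $\Delta\le n^{1/10}$.
Section~\ref{sec:sparsify} presents the pool refinement. Section~\ref{sec:eps} combines it with
left-over subgraphs to prove Theorem~\ref{thm:eps}, and Section~\ref{sec:general} proves
Theorem~\ref{thm:main}. Two routine proofs appear in Appendix~\ref{app}.

\section{The Sampling Algorithm for $\Delta\le n^{1/10}$}\label{sec:small}

\paragraph{Conventions and Tools.}
We assume that $n$ is a sufficiently large power of two, by letting each node simulate at most two
nodes. Logarithms are in base $2$, and a \emph{word} has $O(\log n)$ bits. We write $N(v)$ for the
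neighbors of $v$, $N[I]$ for the set $I$ together with its neighbors, and $e(X)$ for the number of
edges inside $X$. An independent set $I$ \emph{leaves} the edges that have no endpoint in $N[I]$.

Our algorithms repeatedly add an independent set $I$ to the output and delete $N[I]$. The vertex
set of the current subgraph is always known to all nodes, since every node can announce its status
in one round. We sometimes pad a subgraph with isolated dummy vertices, which send no messages and
are dropped from the output. Whenever we prove the existence of an object that depends only on
commonly known parameters, every node finds the lexicographically first such object by exhaustive
search.

Lenzen \cite{Len13} showed that two tasks take $O(1)$ rounds deterministically. The first is
routing messages when every node is the source and the destination of $O(n)$ words. The second is
sorting when every node holds $O(n)$ keys. Appendix~\ref{app} derives the following consequence.

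\begin{lemma}\label{lem:group}
Suppose that every node holds $O(n)$ words, which determine a list of one-word records by a
commonly known rule. Each record has a key, and there are $O(n^2)$ records in total. Then in
$O(1)$ rounds, for every key that has at most $n$ records, these records can be brought to one
node that knows it has all of them. Every node receives $O(n)$ records.
\end{lemma}

We use the Chernoff bound $\Pr[X\ge 2\mu+t]\le e^{-(\mu+t)/3}$, valid for $t\ge0$ and a sum $X$ of
independent $[0,1]$ variables with $\E X\le\mu$. A random variable $f$ is \emph{$v$-subgaussian} if
$\E e^{\theta(f-\E f)}\le e^{\theta^2v/2}$ for all real $\theta$. By McDiarmid's inequality
\cite{McD89}, a function of independent variables that changes by at most $c_i$ when the $i$th
variable changes is $(\frac14\sum_ic_i^2)$-subgaussian. The next lemma is Newman's argument.

\begin{lemma}\label{lem:sampler}
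Consider at most $2^E$ functions on a probability space, each of them $v$-subgaussian. Draw
$T\ge2v(E+5)/\delta^2$ independent points. With probability at least $0.9$, the average of every
function over these points is within $\delta$ of its expectation.
\end{lemma}
\begin{proof}
One function fails with probability at most $2e^{-T\delta^2/(2v)}\le2e^{-E-5}$. Apply the union bound.
\end{proof}

\paragraph{The Randomized Step.}
Let $G$ have $\nu$ vertices and maximum degree at most $D$. Partition its vertices into blocks
$B_1,\dots,B_r$ of size $b$. A \emph{sample} $\sigma=(v_1,\dots,v_r)$ has $v_i\in B_i$, and in a
random sample the $v_i$ are uniform and independent. The greedy algorithm scans $v_1,\dots,v_r$
and adds $v_i$ to $I$ if $v_i\notin N[I]$. The following is a version of the residual sparsity
property of \cite{ACGMW15,GGKMR18}.

\begin{lemma}\label{lem:greedy}
On a random sample, the greedy set leaves at most $\nu b$ edges in expectation. It leaves at least
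$4\nu b$ edges with probability at most $e^{-\nu/D}$.
\end{lemma}
\begin{proof}
Let $X_i$ be the set of vertices outside $N[I]$ after step $i$, and let
$Y_i=\sum_{v\in B_i\cap X_{i-1}}|N(v)\cap X_{i-1}|$. Every edge that is left at the end is counted
in some $Y_i$. Let $R_i=|N(v_i)\cap X_{i-1}|$ if $v_i\in X_{i-1}$, and $R_i=0$ otherwise. Then
$\sum_iR_i\le\nu$, and the expectation of $R_i$ given the first $i-1$ steps is $Y_i/b$. Hence
$\E\sum_iY_i\le\nu b$.

Since $R_i\le D$ and $e^{-t}\le1-t/2$ on $[0,1]$, the conditional expectation of $e^{-R_i/D}$ is at
most $e^{-Y_i/(2bD)}$. Therefore $\E\exp\big(\sum_i(Y_i/(2bD)-R_i/D)\big)\le1$. If
$\sum_iY_i\ge4\nu b$, then the exponent is at least $\nu/D$. Markov's inequality gives the tail bound.
\end{proof}

\paragraph{An $O(\log\log\Delta)$-Round Algorithm.}
When the degrees are small, we can test a whole list of samples at once.

\begin{theorem}\label{thm:small}
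An MIS of an induced subgraph with maximum degree $\Delta\le n^{1/10}$ can be computed
deterministically in $O(\log\log\Delta)$ rounds.
\end{theorem}
\begin{proof}
Pad the subgraph to $n$ vertices, and suppose that it has $dn$ edges. If $d\le256$, we collect it
at one node and solve it there. Otherwise, let $b$ be the power of two with $d\le b^2<4d$, and fix
a partition into blocks of size $b$. There is a list of $\ell=\lceil n^{1/4}\rceil$ samples
$\sigma_1,\dots,\sigma_\ell$ such that:
\begin{enumerate}
\item[(a)] for every graph of maximum degree at most $n^{1/10}$, the greedy set leaves $4nb$ or
more edges on at most $\ell/4$ of the samples;
\item[(b)] every pair of vertices lies in at most $2\ell/b^2$ of the samples.
\end{enumerate}
Indeed, choose the list at random. By Lemma~\ref{lem:greedy}, a fixed graph violates (a) with
probability at most $2^\ell\exp(-n^{0.9}\ell/4)=\exp(-\Omega(n^{1.15}))$, and there are only
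$\exp(O(n^{1.1}\log n))$ graphs. Property (b) follows from the Chernoff bound, since
$\ell/b^2=\Omega(n^{0.15})$.

By (b), $\sum_je(\sigma_j)\le2\ell n$, so at most $\ell/4$ samples span more than $8n$ edges.
Together with (a), this shows that some sample spans at most $8n$ edges and has a greedy set that
leaves fewer than $4nb\le8n\sqrt d$ edges.

Node $j$ is the leader of $\sigma_j$. It first sums the degrees in $G[\sigma_j]$. If
$e(\sigma_j)\le8n$, it collects $G[\sigma_j]$, computes the greedy set $I_j$, and notifies its
members. By two exchanges with its neighbors, every vertex learns, for all $j$, how many of its
edges $I_j$ leaves. It reports this number to leader $j$. Each vertex sends and receives
$O(\ell\Delta)=O(n)$ words, and so does each leader. The leaders announce their totals, and we add
the best set $I_j$ to the output.

Thus, in $O(1)$ rounds, $d/64$ drops to at most $\sqrt{d/64}$. Initially $d\le\Delta$, so
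$O(\log\log\Delta)$ repetitions suffice.
\end{proof}

\section{MIS for $\Delta>n^{1/10}$}
Throughout this section, $\nu$ and $D$ are powers of two with $D\le\nu\le n$. They bound the number
of vertices and the maximum degree of the current subgraph. We set
\[
M=\nu D,\qquad x=n^2/M,\qquad \lambda(x)=1+\max\{0,\ \log(\log n/\log x)\}.
\]
The \emph{spare factor} $x$ compares the bandwidth of the clique with the size of the subgraph.

\subsection{An $O(\lambda(x))$-round algorithm for removing most of the edges}\label{sec:sparsify}

\begin{lemma}\label{lem:main}
Suppose that $D>n^{1/10}$ and $x\ge\log^{500}n$. Let $K$ be the largest power of two that is at
most $\min\{x,D\}^{1/40}$. In $O(\lambda(x))$ rounds, one can deterministically compute an
independent set that leaves at most $M/K^{1/3}$ edges.
\end{lemma}

In this subsection, $G$ denotes the current subgraph, padded to exactly $\nu$ vertices. Note that
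$K\ge\log^{10}n$. We use the parameters
\[
r=K\nu/D,\qquad w=rK^2,\qquad \gamma=6K/r=6D/\nu .
\]

\paragraph{Step (I): Summarizing the edges.}
We first compute a power of two $Q$ and an array of $h=M/Q$ \emph{entries}. Each entry is either
blank or an edge of $G$. Lemma~\ref{lem:array} will show that we can ensure:
\begin{enumerate}
\item[(S1)] every vertex is an endpoint of at most $3D/Q$ entries, and it knows these entries and
their indices;
\item[(S2)] for every vertex set $X$, the fraction of the entries that are edges inside $X$ is
within $1/K$ of $e(X)/M$;
\item[(S3)] $xQ\ge n^{1/20}$.
\end{enumerate}
A vertex $v$ \emph{covers} an entry if that entry is an edge with an endpoint in $N[v]$. By (S1),
every vertex covers at most $(D+1)\cdot3D/Q\le\gamma h$ entries. An entry \emph{survives} a set $I$
if it is not blank and no vertex of $I$ covers it. Let $\res(I)$ be the fraction of the entries
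that survive $I$.

\paragraph{Step (II): Refining the pool.}
A \emph{pool} $\B=(B_1,\dots,B_r)$ is a commonly known sequence of disjoint vertex sets, all of the
same size $b$, which is a power of two. A \emph{witness} is a sequence $W\in[h]^w$ of indices into
the array. For a sample $\sigma$ and a witness $W$, define
\[
Z(\sigma,W)=\min_{I\subseteq\sigma\ \text{independent}}\
\frac1w\,\big|\{s\in[w]:\text{ entry }W_s\text{ survives }I\}\big| .
\]
For a random sample $\sigma$ from $\B$ and an independent uniform witness $W$, let
\[
\Phi(\B)=\E\,Z(\sigma,W),\qquad A(\B)=\E\,e(\sigma),\qquad
\Psi(\B)=K\,\Phi(\B)+\frac{A(\B)}{rK}.
\]
Thus $b^2A(\B)$ is the number of edges that join two different blocks. Our aim is to shrink the
blocks to single vertices while keeping $\Psi$ small.

The initial pool is a partition of all the vertices into $r$ blocks of size $b_0=D/K$. While $b>1$,
we run the following \emph{stage}. Let $y=x\cdot\min\{b_0/b,\,Q\}$, and let $k$ be the largest power
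of two with
\[
k\le\min\{b,\ y^{1/4},\ n^{1/4}\}.
\]
Split each $B_i$ into $k$ equal parts $B_{i,1},\dots,B_{i,k}$. A vector $c\in[k]^r$ defines the
smaller pool $\B^c=(B_{1,c_1},\dots,B_{r,c_r})$. Lemma~\ref{lem:select} provides a list of
$L=k^2K^8\le n$ \emph{candidate} vectors, and each candidate gets its own leader. The leader of $c$
computes $A(\B^c)$ by receiving one count from every vertex, and it discards $c$ if
$A(\B^c)>rK^2$. For the other candidates, the leaders estimate $\Phi(\B^c)$ by
Lemma~\ref{lem:estimate} and announce the resulting estimates of $\Psi(\B^c)$. The pool with the
smallest estimate replaces $\B$.

\paragraph{Step (III): Choosing the independent set.}
Once $b=1$, the pool is a single sample $\sigma$. We compress the array until it fits in one node,
and that node chooses an independent subset of $\sigma$ (Lemma~\ref{lem:extract}).

\begin{mdframed}[backgroundcolor=gray!25]
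\begin{center}\textbf{Algorithm $\Sparsify(G,\nu,D)$}\end{center}
\begin{itemize}
\item Compute the array of entries, and partition the vertices into $r$ blocks.
\item While the blocks have more than one vertex:
\begin{itemize}
\item split every block into $k$ parts, and form the $L$ candidate pools;
\item estimate $\Psi$ for the candidates in parallel, and keep the best one.
\end{itemize}
\item Output a nearly optimal independent subset of the resulting sample.
\end{itemize}
\end{mdframed}

\paragraph{Analysis.}
We begin with Step (I).

\begin{lemma}\label{lem:array}
An array that satisfies (S1)--(S3) can be computed in $O(1)$ rounds.
\end{lemma}
\begin{proof}
If $x\ge n^{1/20}$, take $Q=1$ and keep all the edges. Otherwise $M>n^{1.95}$, and hence
$D>n^{0.95}$. Let $Q$ be the largest power of two that is at most $n^{1/10}$. In both cases (S3) holds.

In the second case, partition the vertices into $O(\sqrt n)$ groups of size at most $\sqrt n$. This
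divides the edges into $O(n)$ sets $F$ according to the groups of their endpoints. Each $F$ has at
most $n$ edges on at most $2\sqrt n$ vertices. We send every $F$ to a node, with $O(1)$ sets per
node. That node finds $F'\subseteq F$ such that
\[
|Q\,e_{F'}(X)-e_F(X)|\le n^{0.9}\ \text{ for all }X,\qquad
\deg_{F'}(v)\le 2\deg_F(v)/Q+9\log n\ \text{ for all }v.
\]
Such a set exists. Keep each edge independently with probability $1/Q$. By Hoeffding's inequality,
the first condition fails with probability at most $2^{2\sqrt n}\cdot2e^{-2n^{0.6}}$. By the
Chernoff bound, the second fails with probability at most $n^{-2}$.

We keep the union of the sets $F'$ and notify the endpoints. Its maximum degree is at most
$2D/Q+O(\sqrt n\log n)\le3D/Q$. The errors add up to $O(n^{1.9})\le M/K$, since $K\le n^{1/800}$.
This gives (S1) and (S2). It also shows that at most $(M/2+M/K)/Q\le h$ edges are kept.

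In both cases, every vertex announces how many kept edges it has to vertices of larger ID. It then
numbers these edges by prefix sums and tells the other endpoints. Unused indices are blank.
\end{proof}

The next lemma shows that few candidates are needed. A direct union bound over all graphs would
give a much longer list. We avoid this by first conditioning on a small random subgraph, in the
spirit of the ghost sample argument of \cite{VC71}.

\begin{lemma}\label{lem:select}
There is a list of $L=k^2K^8$ vectors in $[k]^r$, depending only on the parameters, with the
following property. For every graph, array and pool $\B$ with $A(\B)\le rK^2$, the average of
$\Psi(\B^c)$ over the list is at most $2\Psi(\B)+3$.
\end{lemma}
\begin{proof}
Choose independently a uniform \emph{representative} $u_{i,a}\in B_{i,a}$ for every $i\in[r]$ and
$a\in[k]$, and a uniform witness $W$. Define
\[
f_{u,W}(c)=Z\big((u_{1,c_1},\dots,u_{r,c_r}),\,W\big).
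\]
For every fixed $c$, we have $\E_{u,W}f_{u,W}(c)=\Phi(\B^c)$. For a uniform $c\in[k]^r$, we have
$\E_{u,W}\E_cf_{u,W}(c)=\Phi(\B)$.

Call $(u,W)$ \emph{typical} if both of the following hold:
\begin{enumerate}
\item[(i)] at most $k^2rK^3$ edges join representatives from different blocks;
\item[(ii)] every representative covers the entry $W_s$ for at most $2\gamma w=12K^3$ positions $s$.
\end{enumerate}
The expected number of edges in (i) is $k^2A(\B)$, so (i) fails with probability at most $1/K$. By
the Chernoff bound, (ii) fails with probability at most $ne^{-\gamma w/3}\le1/K$.

Consider all functions $f_{u,W}$ that arise from a typical pair, over all graphs, arrays and pools.
Such a function is determined by the edges in (i), the sets of positions in (ii), and the set of
positions whose entries are blank. Hence there are at most $2^E$ functions, where
$E=O(k^2rK^3\log n)$. When $c_i$ changes, we may remove $u_{i,c_i}$ from an optimal set $I$. By
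(ii), this increases the surviving fraction by at most $2\gamma$. So each function changes by at
most $2\gamma$ per coordinate, and it is $v$-subgaussian with $v=r\gamma^2=36K^2/r$.

Now $2v(E+5)K^2=O(k^2K^7\log n)\le L$. By Lemma~\ref{lem:sampler}, with probability at least $0.9$
a random list of $L$ vectors approximates the mean of all these functions within $1/K$. Also, by
the Chernoff bound, with probability $1-o(1)$ every two coordinates take every pair of values in
at most $2L/k^2$ vectors. Fix a list with both properties.

We take the expectation over $(u,W)$ and use $0\le f_{u,W}\le1$ for atypical pairs. This bounds the
average of $\Phi(\B^c)$ over the list by $\Phi(\B)+3/K$. An edge between two blocks of $\B$ lies in
at most a $2/k^2$ fraction of the candidate pools, and it adds $(k/b)^2$ to $A$ in each of them.
So the average of $A(\B^c)$ is at most $2A(\B)$. The lemma follows.
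\end{proof}

We next show how to estimate $\Phi$, at a cost that decreases with the size of the pool.

\begin{lemma}\label{lem:estimate}
Let $\B$ be a pool with block size $b$ and $A(\B)\le rK^2$. Put $\mu=rbD+h$ and
$T=K^5\lceil\mu/r\rceil$. There is a commonly known list of pairs $(\sigma_j,W_j)$, $j\in[T]$, such
that the average of $Z(\sigma_j,W_j)$ is within $1/K$ of $\Phi(\B)$. Moreover, the vertices can
locally generate at most $2K^9\mu$ records with keys in $[T]$, such that the records with key $j$
determine $Z(\sigma_j,W_j)$, and at most $T/K$ keys have more than $n$ records.
\end{lemma}
\begin{proof}
Order each block by ID, so that a pair $(\sigma,W)$ is a point of $[b]^r\times[h]^w$. Let $P$ be
the union of the blocks. As a function on this space, $Z$ is determined by the blocks, the at most
$rbD$ edges that touch $P$, and the array. Over all inputs there are therefore at most $2^E$ such
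functions, where $E=O(\mu\log n)$.

The function $\sigma\mapsto\E_WZ(\sigma,W)$ changes by at most $\gamma$ when one vertex of $\sigma$
changes, because a vertex covers at most a $\gamma$ fraction of the entries. For a fixed $\sigma$,
the value $Z(\sigma,W)$ changes by at most $1/w$ when one index of $W$ changes. Applying
McDiarmid's inequality first to $W$ and then to $\sigma$ shows that $Z$ is $v$-subgaussian with
$v=(r\gamma^2+1/w)/4\le10K^2/r$. Since $2v(E+5)K^2=O(K^4\mu\log n/r)\le T$,
Lemma~\ref{lem:sampler} shows that $T$ random points give the required accuracy for all inputs
with probability at least $0.9$.

With probability $1-o(1)$, these points also satisfy the following, for an absolute constant $C$:
\begin{enumerate}
\item[(a)] every vertex of $P$ lies in at most $2T/b$ of the samples, and every index of the array
occurs in at most $2Tw/h$ of the witnesses;
\item[(b)] for all $J\subseteq[T]$ and $S\subseteq P$,
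\[
\sum_{j\in J}|\sigma_j\cap S|\le 2|J||S|/b+C(|J|+|S|)\log n .
\]
\end{enumerate}
Property (a) follows from the Chernoff bound, since $T/b\ge K^5$ and $Tw/h\ge K^5$. For fixed $J$
and $S$, the sum in (b) is a sum of independent indicators with mean $|J||S|/b$. As $T\le n^3$,
there are at most $n^{3(|J|+|S|)}$ pairs of sets with the given sizes. The Chernoff bound and a
union bound give (b). Neither property refers to the graph, so one list works for all inputs.

For a vertex $u$, let $J_1(u)=\{j:u\in\sigma_j\}$. Let $S_1(u)$ be the set of its neighbors in the
other blocks if $u\in P$, and the empty set otherwise. Let $J_2(u)$ be the set of all $j$ such that
$W_j$ points to an entry with endpoint $u$, and let $S_2(u)=N(u)\cap P$. Vertex $u$ generates the
following records with key $j$:
\begin{itemize}
\item for $a\in\{1,2\}$ with $j\in J_a(u)$, the edge $uv$ for every $v\in\sigma_j\cap S_a(u)$;
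\item for every position $s$ at which $W_j$ points to an entry with endpoint $u$, that position and
that entry.
\end{itemize}
These records reveal $G[\sigma_j]$, the entries named by $W_j$, and the vertices of $\sigma_j$ that
cover them. So they determine $Z(\sigma_j,W_j)$.

There are at most $2Tw$ records of the second kind. To count those of the first kind, we apply (b)
to each pair $J_a(u),S_a(u)$. By (a) and (S1),
\[
|J_1(u)|\le 2T/b,\qquad |J_2(u)|\le(3D/Q)(2Tw/h)=6Tw/\nu .
\]
Also, $\sum_u|S_1(u)|=2b^2A(\B)$ and $\sum_u|S_2(u)|\le rbD$. The terms $2|J||S|/b$ therefore add
up to at most
\[
8TA(\B)+12Tw\cdot rD/\nu\ \le\ 8TrK^2+12TrK^3 .
\]
For the remaining terms, we have $\sum_u|J_1(u)|=Tr$, $\sum_u|J_2(u)|\le2Tw$, and
$\sum_u|S_a(u)|\le rbD\le Tr$. They contribute $O(TrK^2\log n)$. Altogether there are at most
$TrK^4\le2K^9\mu$ records. The number of keys with more than $n$ records is at most
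$TrK^4/n\le TK^5/D\le T/K$.
\end{proof}

\begin{lemma}\label{lem:stages}
Step (II) takes $O(\lambda(x))$ rounds, and the final pool has $\Psi\le K^{1/2}$.
\end{lemma}
\begin{proof}
\emph{The cost of a stage.} Apply Lemma~\ref{lem:estimate} to every candidate that was not
discarded, and add the name of the candidate to the keys. If the current block size is $b$, then a
candidate has $\mu\le rbD+h=Mb/b_0+M/Q\le2Mx/y$. The total number of records is at most
\[
L\cdot2K^9\mu\ \le\ 4k^2K^{17}\,Mx/y\ \le\ 4n^2 ,
\]
because $k^2\le y^{1/2}$ and $K^{17}\le x^{1/2}\le y^{1/2}$. By Lemma~\ref{lem:group}, in $O(1)$
rounds each key with at most $n$ records is gathered at one node, which computes its value of $Z$.
The other keys count as zero. For each candidate, every node sends the sum of its values to the
leader. This sum is a multiple of $1/w$ and fits in a word. Each leader thus learns $\Phi(\B^c)$
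within $2/K$, and hence $\Psi(\B^c)$ within $2$.

\emph{The number of stages.} Consider a stage other than the last, so that $k$ is not limited by
$b$. If $y<n^{1/20}$, then (S3) implies $y=xb_0/b$, and $k\ge y^{1/4}/2\ge y^{1/5}$. The stage then
raises $xb_0/b$ to at least its $6/5$th power. Once $y\ge n^{1/20}$, every stage but the last has
$k\ge n^{1/80}/2$, so $O(1)$ more stages suffice. The number of stages is therefore
$O(\lambda(x))$, and it is also at most $\log_{6/5}\log n+O(1)$.

\emph{The potential.} For the initial pool, $A\le M/b_0^2=rK$. Taking $I$ to be the greedy set,
Lemma~\ref{lem:greedy} and (S2) give $\Phi\le\nu b_0/M+1/K=2/K$. Thus $\Psi\le3$ initially.

We claim that $\Psi+7\le10\cdot2^s$ after $s$ stages. By the bound on the number of stages,
$10\cdot2^s=O(\log^4n)\le K^{1/2}$ for every $s$ that occurs. Suppose that the claim holds before a
stage. Then $A(\B)\le rK\Psi(\B)\le rK^2$, so Lemma~\ref{lem:select} gives a candidate $c$ with
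$\Psi(\B^c)\le2\Psi(\B)+3\le K^{1/2}$. This candidate has $A(\B^c)\le rK^2$ and is not discarded.
The estimates are accurate within $2$, so the chosen pool has potential at most $2\Psi(\B)+7$.
This proves the claim.
\end{proof}

Step (III) uses the standard merge-and-reduce construction of $\epsilon$-approximations \cite{Mat95}.

\begin{lemma}\label{lem:extract}
Let $\B$ consist of a single sample $\sigma$, with $e(\sigma)\le rK^2$. In $O(1)$ rounds, one can
find an independent set $I\subseteq\sigma$ with $\res(I)\le\Phi(\B)+O(1/K)$.
\end{lemma}
\begin{proof}
For a fixed $I\subseteq\sigma$, the surviving fraction of a random witness has mean $\res(I)$ and is
$1/(4w)$-subgaussian. There are $2^r$ sets $I$. The expected maximum, over $I$, of $\res(I)$ minus
this fraction is therefore at most $\sqrt{r\ln2/(2w)}\le1/K$. Hence some independent
$I\subseteq\sigma$ has $\res(I)\le\Phi(\B)+1/K$. It remains to find a set that is nearly as good.

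The \emph{signature} of a non-blank entry is the set of vertices of $\sigma$ that cover it. The
signatures have total size at most $r\gamma h=6Kh$. Each endpoint $u$ of an entry generates one
record for the entry itself and one for every vertex of $\sigma\cap N[u]$, with the index of the
entry as the key. There are $O(Kh)=O(n^2)$ records, and at most $2r+2\le n$ per key. So
Lemma~\ref{lem:group} assembles all the signatures. We blank the entries whose signatures have
more than $K^2$ vertices. This changes every value $\res(I)$ by at most $6/K$.

Let $g=n/K^2$. As long as the array has more than $g$ entries, we cut it into intervals of $g$
entries and send the signatures of each interval to a separate node. There are at most $h/g\le n$
intervals, each of $O(n)$ words. The node replaces its interval by $w$ of its entries, with
repetitions allowed, so that the surviving fraction changes by at most $1/K$ for every
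$I\subseteq\sigma$. By Hoeffding's inequality, a random choice fails with probability at most
$2^r\cdot2e^{-2w/K^2}<1$, so such a replacement exists.

All lengths are powers of two, and each iteration shortens the array by a factor of
$g/w\ge D/K^5\ge n^{1/20}$. After $O(1)$ iterations, the array fits in one node, and every value
$\res(I)$ has changed by $O(1/K)$. This node also collects the at most $rK^2\le n$ edges of
$G[\sigma]$. It then picks the best independent subset of $\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
By Lemma~\ref{lem:stages}, the final pool has $\Phi\le K^{-1/2}$ and $A\le rK^2$. By
Lemma~\ref{lem:extract} and (S2), the output leaves $O(M/K^{1/2})\le M/K^{1/3}$ edges. The round
bound follows from Lemmas~\ref{lem:array}, \ref{lem:stages} and~\ref{lem:extract}.
\end{proof}

\subsection{An $O(\log\log\Delta)$-round algorithm for $\Delta\le n^{1-\epsilon}$}\label{sec:eps}
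Lemma~\ref{lem:main} reduces the number of edges. We turn this into a reduction of the maximum
degree by postponing the few vertices whose degrees remain large.

\begin{mdframed}[backgroundcolor=gray!25]
\begin{center}\textbf{Algorithm $\RecMIS(U,\nu,D)$}\end{center}
Input: a vertex set $U$ with $|U|\le\nu$, such that $G[U]$ has maximum degree at most $D$.
\begin{itemize}
\item Set $V^*=\emptyset$. While $D>n^{1/10}$, run the following \emph{phase}:
\begin{itemize}
\item add $I=\Sparsify(G[U],\nu,D)$ to the output, and delete $N[I]$ from $U$ and $V^*$;
\item let $R$ be the largest power of two that is at most $K^{1/9}$;
\item move the vertices of degree more than $D/R$ in $G[U]$ from $U$ to $V^*$;
\item replace $D$ by $D/R$.
\end{itemize}
\item Add an MIS of $G[U]$ by Theorem~\ref{thm:small}, and delete its neighbors from $V^*$.
\item If $V^*\ne\emptyset$, recurse on the left-over subgraph $G[V^*]$. Use the least power of two
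$\nu'\ge|V^*|$, and the minimum of $\nu'$ and the input value of $D$.
\end{itemize}
\end{mdframed}

\begin{lemma}\label{lem:rec}
If $x=n^2/(\nu D)\ge\log^{500}n$, then $\RecMIS$ computes an MIS of $G[U]$ in
$O(\lambda^3+\lambda\log\log n)$ rounds, where $\lambda=\lambda(x)$.
\end{lemma}
\begin{proof}
The neighbors of every chosen vertex are deleted from both $U$ and $V^*$, so the output is
independent. Before the recursive call, every vertex outside $V^*$ is chosen or has a chosen
neighbor. So the output is maximal, by induction.

Consider one level of the recursion, and put $\xi=\min\{x,n^{1/10}\}$. Let $D_j$, $x_j$ and $R_j$ be
the parameters of its $j$th phase. By the choices of $K$ and $R$,
\[
R_j\ge\min\{x_j,D_j\}^{1/400}\ge\xi^{1/400},\qquad x_{j+1}=x_jR_j .
\]
While $x_j<n^{1/10}$, we have $x_{j+1}\ge x_j^{1+1/400}$. Afterwards, every phase divides the degree
bound by at least $n^{1/4000}$. Hence there are $O(\lambda)$ phases. By Lemma~\ref{lem:main} and
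Theorem~\ref{thm:small}, the level takes $O(\lambda^2+\log\log n)$ rounds.

Phase $j$ leaves at most $\nu D_j/R_j^3$ edges in $G[U]$, so it moves at most $2\nu/R_j^2$ vertices
to $V^*$. Since $\lambda=O(\log\log n)$ and $\xi^{1/400}\ge\log n$,
\[
|V^*|\le O(\lambda)\cdot\frac{\nu}{\xi^{1/200}}\le\frac{\nu}{2\,\xi^{1/400}} .
\]
Thus $\nu'\le\nu/\xi^{1/400}$, and the spare factor of the recursive call is at least
$x\,\xi^{1/400}$. After $O(\lambda)$ levels, the spare factor is at least $n^{1/10}$. From then on,
every level divides $\nu$ by at least $n^{1/4000}$. So there are $O(\lambda)$ levels in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
If $\Delta\le n^{1/10}$, apply Theorem~\ref{thm:small}. Otherwise, run $\RecMIS$ with $\nu=n$ and
with $D$ the least power of two that is at least $\Delta$. Then $x\ge n^\epsilon/2$, so
$\lambda=O(1)$. By Lemma~\ref{lem:rec}, the algorithm takes $O(\log\log n)=O(\log\log\Delta)$ rounds.
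\end{proof}

\subsection{MIS Algorithm for General Graphs}\label{sec:general}
It remains to obtain a polylogarithmic spare factor when the graph is very dense. For this we use a
standard derandomization of a Luby step \cite{Lub86,CPS17,CDP20a}, proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:luby}
Suppose that the current subgraph has maximum degree at most $D$, where $2\le D\le n$ is a power of
two. Let $H$ be its set of vertices of degree at least $D/2$. In $O(1)$ rounds, one can
deterministically find an independent set $I$ with $|N[I]\cap H|\ge|H|/12$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:small}, we may assume that $\Delta>n^{1/10}$, so that
$\log\log n=O(\log\log\Delta)$. Let $\tau$ be the least power of two that is at least $\log^{500}n$.

Start with $D=n$ and an empty left-over set. We apply Lemma~\ref{lem:luby} repeatedly, each time
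adding $I$ to the output and deleting $N[I]$ from the graph and from the left-over set. Degrees
never increase, so after $O(\log\log n)$ applications we have $|H|\le n/(\tau\log n)$. We then move
$H$ to the left-over set and halve $D$. After $\log\tau=O(\log\log n)$ halvings, the remaining graph
has maximum degree at most $n/\tau$, and the left-over set has at most $n/\tau$ vertices. This takes
$O((\log\log n)^2)$ rounds.

Now run $\RecMIS$ on the remaining graph with $\nu=n$ and $D=n/\tau$. Finally, run it on the
undominated left-over vertices with $\nu=D=n/\tau$. Both calls have $x\ge\tau$ and
$\lambda=O(\log\log n)$. By Lemma~\ref{lem:rec}, they take $O((\log\log n)^3)$ rounds.
\end{proof}

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:group}]
Every node $v$ announces the length $m_v$ of its list and is given $\lceil m_v/n\rceil$ helpers.
There are $O(n)$ helpers in total, and every node plays the role of $O(1)$ of them. Node $v$ spreads
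its $O(n)$ words evenly over all the nodes. Each node forwards the $O(1)$ words that it received
from $v$ to every helper of $v$. So every node sends and receives $O(n)$ words. Each helper of $v$
can now compute the list of $v$, and it keeps its own segment of at most $n$ records.

We sort the records by key, adding dummy records so that every node receives a batch of the same
size, between $n$ and $O(n)$. A key with at most $n$ records then occupies at most two consecutive
nodes. Every node announces its first and last keys and their multiplicities. For each split key
with at most $n$ records, the second node passes its share to the first.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:luby}]
Identify the IDs with distinct elements of the field with $4n$ elements, and apply a random affine
map to them. Mark a vertex if the first $\log(4D)$ bits of its image are zero. The marks
$X_u\in\{0,1\}$ are pairwise independent with mean $p=1/(4D)$, and the seed has $O(\log n)$ bits.
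Let $I$ consist of the marked vertices that have no marked neighbor.

Every $v\in H$ fixes a set $S_v$ of $D/2$ neighbors and informs them. Define
\[
f_v=\sum_{u\in S_v}X_u-\sum_{\{u,u'\}\subseteq S_v}X_uX_{u'}
-\sum_{u\in S_v}\ \sum_{u'\in N(u)}X_uX_{u'} .
\]
The first two sums together are at most $1$. If $S_v\cap I=\emptyset$, then the third sum is at least
the first, so $f_v\le0$. Hence $\sum_{v\in H}f_v\le|N[I]\cap H|$. By pairwise independence,
$\E f_v\ge\frac18-\frac1{128}-\frac1{32}>\frac1{12}$.

Charge the first two sums to $v$, and charge the terms $X_uX_{u'}$ of the third sum to $u$. Every node
can then evaluate its share of $\sum_vf_v$ for any seed. As in \cite{Par18}, we fix the seed in
$O(1)$ chunks of at most $\log n$ bits. Each value of the next chunk has a leader, which adds up the
conditional expectations of all the shares. After scaling by the number of seeds, these are integers
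of $O(\log n)$ bits. We keep the value with the largest total. The final seed satisfies
$\sum_vf_v\ge|H|/12$.
\end{proof}

\end{document}
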